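\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bg}{\overline{G}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathcal T}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{The dimension of quotients of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

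\begin{abstract}
We show that the dimension of a hyperbolic group cannot always be lowered by passing to a quotient. For every $n\geqslant 2$ we construct a torsion-free hyperbolic group of cohomological dimension $n$ all of whose infinite quotients have rational homological dimension and asymptotic dimension at least $n$. Every action of this group on a rationally acyclic complex of dimension less than $n$ has a finite orbit. Combining these lower bounds with the upper bounds that Petrosyan and Sun obtained from Dehn filling, we determine the cohomological dimensions of all its quotients, and we show that every finitely generated acylindrically hyperbolic group has an acylindrically hyperbolic quotient that is rigid in the same way.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quotients of hyperbolic groups}
A non-elementary hyperbolic group has a great many quotients. Every countable group embeds in one of them, and any two such groups have a non-elementary hyperbolic quotient in common. Statements of this kind were first proved by small cancellation theory (see for example \cite{Ols93}). They now also follow from group theoretic Dehn filling \cite{Osi07,GM08}, and they extend to acylindrically hyperbolic groups \cite{DGO17,Hul16}.

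\subsection{Cohomology of Dehn fillings}
Petrosyan and Sun \cite{PS} computed the effect of Dehn filling on cohomology. Let $H$ be hyperbolically embedded in $G$, let $N\lhd H$ be sufficiently deep, and let $\bg$ be the quotient of $G$ by the normal closure of $N$. They showed that the pairs $(G,H)$ and $(\bg,H/N)$ have the same cohomology with coefficients in any $\bg$-module $A$, and that
\begin{equation}\label{eq:PS}
H^k(\bg;A)\cong H^k(G;A)\oplus H^k(H/N;A)\qquad\text{for } k\geqslant\cd(H)+2 .
\end{equation}
This gives upper bounds on the dimension of the quotients mentioned above.

\begin{theorem}[{Petrosyan--Sun \cite[Section 2.3]{PS}}]\label{thm:PS}
~
\begin{enumerate}
\item[(a)] If $G$ is a non-elementary hyperbolic group and $C$ is a hyperbolic group, then $C$ embeds in a hyperbolic quotient $\bg$ of $G$ with $\cd(\bg)\leqslant\max\{\cd(G),\cd(C)\}$.
\item[(b)] Finitely generated acylindrically hyperbolic groups $G$ and $G'$ have a common acylindrically hyperbolic quotient $\bg$ with $\cd(\bg)\leqslant\max\{\cd(G),\cd(G')\}$. If $G$ and $G'$ are of type $FP_m$, where $2\leqslant m\leqslant\infty$, then so is $\bg$.
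\end{enumerate}
\end{theorem}

\subsection{Motivation: lowering the dimension}
In these constructions $H$ is free, so by \eqref{eq:PS} the filling can add cohomology above degree two but cannot remove any. On the other hand, many hyperbolic groups do have quotients of much smaller dimension. For instance, a non-elementary cubulated hyperbolic group of any dimension has a finite index subgroup that maps onto a free group of rank two \cite{Ago13}. One would like to know whether the bounds in Theorem \ref{thm:PS} reflect the method or the groups.

\begin{question}\label{q:main}
Is there a number $d$ such that every non-trivial torsion-free hyperbolic group has an infinite quotient of dimension at most $d$? Can one take $d=2$?
\end{question}

We answer this negatively, for cohomological, homological and asymptotic dimension at once. In every dimension there is a hyperbolic group whose dimension cannot be lowered at all.

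\section{Statements of main results}

\subsection{Hyperbolic groups without low-dimensional quotients}
We write $\hd_\Q$ for rational homological dimension and $\asdim$ for asymptotic dimension. The definitions, and our conventions on actions, are in Section \ref{sec:dim}.

\begin{theo}\label{thm:A}
For every $n\geqslant2$ there is a torsion-free hyperbolic group $G_n$ with a finite $n$-dimensional classifying space and $\cd(G_n)=n$, such that the following hold for $G=G_n$ and for every subgroup $G$ of finite index in $G_n$.
\begin{enumerate}
\item[(i)] Every infinite quotient $\bg$ of $G$ satisfies
\[\cd(\bg)\geqslant\hd_\Q(\bg)\geqslant n .\]
Moreover, $\hd_\Q(\bg,\mathcal H)\geqslant n$ for every non-empty family $\mathcal H$ of subgroups of infinite index in $\bg$.
\item[(ii)] Every infinite Schreier graph of $G$ has asymptotic dimension at least $n$. In particular, $\asdim(\bg)\geqslant n$ for every infinite quotient $\bg$.
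\item[(iii)] Every action of $G$ on a $\Q$-acyclic complex of dimension less than $n$ has a finite orbit.
\item[(iv)] $H^k(G;\Q[G/H])=0$ for all $k<n$ and all subgroups $H<G$ of infinite index.
\end{enumerate}
\end{theo}

The bounds are sharp, as the group itself and its action on the universal cover of its classifying space show. No finiteness assumption is made on the quotients or on the complexes, and the quotients may have torsion. Properties (i)--(iii) pass to quotients.

A finite orbit in a complete CAT(0) space yields a fixed point. So (iii) implies that $G_n$ has Farb's property $FA_{n-1}$ \cite{Far09}, and for $n=2$ it implies Serre's property $FA$. Earlier results in the direction of (iii) are of three kinds.
\begin{itemize}
\item Arzhantseva, Bridson, Januszkiewicz, Leary, Minasyan and \'Swi\k{a}tkowski \cite{ABJLMS} built hyperbolic groups that fix a point in every mod $p$ acyclic complex of a given dimension. Their argument applies Smith theory to finite $p$-subgroups. It does not apply to torsion-free groups or to rational coefficients.
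\item Fournier-Facio and Sun \cite{FS} built torsion-free groups that fix a point in every finite-dimensional contractible complex. These have infinite cohomological dimension and are not hyperbolic.
\item Fr\k{a}czyk and Lowe \cite{FL} proved that actions of cocompact lattices in $F_4^{(-20)}$ on contractible $2$-complexes have finite orbits. Bader, Bader, Bader and Sauer \cite{BBBS} proved the analogue for lattices in semisimple groups and acyclic complexes of dimension below the rank. See \cite{BS} for the relation with higher property (T).
\end{itemize}
The lattices in $F_4^{(-20)}$, which have dimension $16$, are the only source known to us of torsion-free hyperbolic groups with such a property beyond trees. Irreducible lattices of higher rank are not hyperbolic, and their infinite quotients have finite kernel.

\subsection{A spectral criterion}
Theorem \ref{thm:A} comes from a local criterion. A \emph{$\lambda$-expander} of dimension $n\geqslant 2$ is an $(n+1)$-partite complex, connected and with connected links, in which the random walk on each one-dimensional link has second eigenvalue at most $\lambda$ (Definition \ref{def:exp}).

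\begin{theo}\label{thm:B}
For every $n\geqslant2$ there is $\lambda>0$ with the following property. If $X$ is a finite $\lambda$-expander of dimension $n$, then $G=\pi_1(X)$ satisfies \textup{(i)--(iii)} of Theorem \ref{thm:A}, and $H^k(X;\Q[G/H])=0$ for all $k<n$ and all subgroups $H<G$ of infinite index.
\end{theo}

The hypothesis is that of Garland's theorem \cite{Gar73}, which gives vanishing with unitary coefficients such as $\ell^2(G/H)$. Our deduction of dimension bounds needs the finitely supported coefficients $\Q[G/H]$.

\subsection{Quotients of acylindrically hyperbolic groups}
The lower bounds above meet the upper bounds of Theorem \ref{thm:PS}.

\begin{corollary}\label{cor:spectrum}
The cohomological dimensions of the non-trivial quotients of $G_n$ are exactly $n,n+1,n+2,\dots,\infty$, and each is attained by a hyperbolic quotient. The boundary of every infinite hyperbolic quotient of $G_n$ has topological dimension at least $n-1$.
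\end{corollary}

Thus for $n\geqslant 3$ no quotient of $G_n$ is a hyperbolic group with Menger curve boundary. Compare \cite{Ioa}, where such boundaries are shown to persist under certain Dehn fillings.

\begin{corollary}\label{cor:AH}
Let $G$ be a finitely generated acylindrically hyperbolic group and let $n\geqslant2$. Then $G$ has an acylindrically hyperbolic quotient $\bg$ that satisfies \textup{(i)--(iii)} of Theorem \ref{thm:A} and
\[n\leqslant\cd(\bg)\leqslant\max\{\cd(G),n\}.\]
If $G$ is of type $FP_m$, where $2\leqslant m\leqslant\infty$, then so is $\bg$.
\end{corollary}

\begin{corollary}\label{cor:infinite}
Every countable acylindrically hyperbolic group has a finitely generated acylindrically hyperbolic quotient all of whose infinite quotients have infinite rational homological dimension and infinite asymptotic dimension.
\end{corollary}

In Section \ref{sec:fixed} we also replace finite orbits by global fixed points.

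\subsection{A few words on the proofs of the main results}
The cohomology group in (iv) is the compactly supported cohomology of an infinite cover of $X$. To show that it vanishes we prove that a cochain whose coboundary has small support differs from a coboundary on a small set. Local-to-global theorems of this kind are due to Kaufman--Kazhdan--Lubotzky \cite{KKL}, Evra--Kaufman \cite{EK} and Dikstein--Dinur \cite{DD}. They assume the same inequality in all links, and our Lemma \ref{lem:local} adapts the argument of \cite{DD}. We have only spectral information on the links. We therefore measure real cochains with the function $\min\{x^2,1\}$, so that Garland's method controls the small values and the local-to-global argument controls the large ones. Rescaling then removes the smallness hypothesis, which allows an induction on dimension. Parts (i) and (iii) follow by dimension shifting, and (ii) by a filling argument in the manner of Gromov \cite{Gro10}.

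It remains to find expanders with hyperbolic fundamental group. As in \cite{KO}, ours are coset complexes. We need them to have no short induced cycles, so that the theory of Januszkiewicz and \'Swi\k{a}tkowski \cite{JS} applies. Finite groups with such coset complexes were built using retractions in \cite{JS,ABJLMS}, and in a different language in \cite{Ott12}, but these constructions do not provide a spectral gap. We use $p$-groups whose nilpotency class does not depend on $p$, for which the gap follows from an argument of \cite{EJK}. The groups are defined by functions on a free product that are indexed by oriented trees. These are variants of the configuration pairing of Sinha and Walter \cite{SW} and of the letter-linking invariants of Monroe and Sinha \cite{MS}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains definitions. The filling inequality is proved in Section \ref{sec:filling} and Theorem \ref{thm:B} in Section \ref{sec:quot}. In Section \ref{sec:construct} we construct the expanders and prove Theorem \ref{thm:A}. The applications are in Section \ref{sec:appl}.

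\section{Preliminaries}\label{sec:prelim}

\subsection{Dimensions of groups}\label{sec:dim}
The \emph{rational homological dimension} $\hd_\Q(G)$ is the least length of a resolution of $\Q$ by flat $\Q G$-modules. It is at most $\cd(G)$. For a non-empty family $\mathcal H$ of subgroups, let $\Delta$ be the kernel of the augmentation $\bigoplus_{H\in\mathcal H}\Q[G/H]\to\Q$. Following \cite{BE78}, $\hd_\Q(G,\mathcal H)$ is one more than the flat dimension of $\Delta$.

A metric space has \emph{asymptotic dimension} at most $d$ if, for every $R$, it has a cover by sets of uniformly bounded diameter such that each ball of radius $R$ meets at most $d+1$ of them. This is a quasi-isometry invariant.

An \emph{action on a complex} is a cellular action on a CW complex in which the stabilizer of each cell fixes it pointwise. Simplicial actions are of this form after barycentric subdivision.

\subsection{Systolic complexes}
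A simplicial complex is \emph{$7$-large} if it is flag and has no induced cycle of length $4$, $5$ or $6$. Its links then have the same property, so its universal cover is $7$-systolic in the sense of \cite{JS}.

\begin{theorem}[{Januszkiewicz--\'Swi\k{a}tkowski \cite[Theorems 2.1 and 4.1]{JS}}]\label{thm:JS}
A finite connected $7$-large complex is aspherical, and its fundamental group is hyperbolic.
\end{theorem}

\subsection{Partite complexes}\label{sec:partite}
Let $S$ be a totally ordered set with $r\geqslant1$ elements, called \emph{types}. A \emph{partite complex of rank $r$} is a non-empty locally finite simplicial complex $X$, with a type assigned to each vertex, such that:
\begin{itemize}
\item every simplex lies in a \emph{chamber}, that is, a simplex with exactly one vertex of each type;
\item every link of dimension at least one is connected, including the link $X$ of the empty simplex.
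\end{itemize}
So $\dim X=r-1$. Let $\Omega$ be the set of chambers. Give it the uniform probability measure $\mu$ if $X$ is finite, and the counting measure $\mu$ otherwise.

For $I\subseteq S$, an \emph{$I$-residue} is the set of chambers containing a given simplex of type $S\sm I$. It is the set of chambers of the link of that simplex, and it is finite if $I\neq S$. Let $E_I$ be the orthogonal projection of $L^2(\Omega,\mu)$ onto the functions that are constant on $I$-residues. Thus $E_I$ averages over $I$-residues, except that $E_S=0$ when $X$ is infinite. We write $E_i$ and $E_{ij}$ for $E_{\{i\}}$ and $E_{\{i,j\}}$. Since links are connected, any two chambers of an $I$-residue are joined by a sequence of chambers in which consecutive terms share an $\{i\}$-residue for some $i\in I$. Hence
\begin{equation}\label{eq:image}
\im E_I=\bigcap_{i\in I}\im E_i .
\end{equation}

\begin{definition}\label{def:exp}
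A partite complex is a \emph{$\lambda$-expander} if $\|E_iE_j-E_{ij}\|\leqslant\lambda$ for all distinct $i,j\in S$.
\end{definition}

This can be checked on each $\{i,j\}$-residue separately. So links of $\lambda$-expanders are $\lambda$-expanders, and if $r\geqslant3$ then so are their connected covers.

For $J\subseteq S$, let $C^J$ be the space of finitely supported real functions on $\Omega$ that are constant on $(S\sm J)$-residues. For $J\neq\emptyset$ these are the finitely supported functions on simplices of type $J$. Put $C^k=\bigoplus_{|J|=k+1}C^J$, and for $f=(f_J)\in C^k$ put
\[
(\delta f)_J=\sum_{j\in J}\epsilon(j,J)f_{J\sm j},\qquad \epsilon(j,J)=(-1)^{|\{i\in J\,:\,i<j\}|},\qquad \|f\|^2=\sum_J\|f_J\|^2 .
\]
If $X$ is finite, this is the augmented simplicial cochain complex. If $X$ is infinite, then $C^{-1}=0$ and it is the complex $C^*_c(X;\R)$ of compactly supported cochains. In both cases $C^{-2}=0$.

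\section{Cohomology of expanders}\label{sec:filling}

We measure cochains with two functions:
\[
\psi_0(x)=\begin{cases}1&x\neq0,\\0&x=0,\end{cases}\qquad\qquad \psi_1(x)=\min\{x^2,1\}.
\]
Both are even, take values in $[0,1]$, and satisfy
\begin{equation}\label{eq:subadd}
\psi_\nu(x_1+\dots+x_s)\leqslant s\bigl(\psi_\nu(x_1)+\dots+\psi_\nu(x_s)\bigr).
\end{equation}
For $f\in C^k$ and $\nu\in\{0,1\}$, let
\[
w_\nu(f)=\sum_J\int\psi_\nu(f_J)\,d\mu,\qquad |f|_\nu=\inf_{g\in C^{k-1}}w_\nu(f+\delta g).
\]
We call $f$ \emph{$\nu$-minimal} if $w_\nu(f)=|f|_\nu$. The infimum is attained for $\nu=0$, because $w_0$ takes a discrete set of values. It is also attained for $\nu=1$ when $X$ is finite. Indeed, $w_1(h)$ is the minimum, over all sets $D$ of pairs $(J,\text{chamber})$, of the measure of $D$ plus the squared norm of $h$ outside $D$, and for each $D$ we have a finite-dimensional least squares problem.

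A partite complex of rank $r$ \emph{satisfies $F_\nu(K)$} if
\[
|f|_\nu\leqslant K\,w_\nu(\delta f)\qquad\text{for all } f\in C^k\text{ with } -1\leqslant k\leqslant r-2 .
\]

\begin{proposition}\label{prop:filling}
For every $r$ there are $\lambda>0$ and $K$ such that every $\lambda$-expander of rank at most $r$, finite or infinite, satisfies $F_0(K)$.
\end{proposition}

\subsection{Garland's method}
The next two lemmas are forms of known results \cite{Gar73,DJ02,Kas11}. We include the short proofs.

\begin{lemma}\label{lem:angles}
In a $\lambda$-expander of rank $r$ with $\lambda\leqslant 1/(2r)$, we have
\[\|E_IE_t-E_{I\cup t}\|\leqslant\eta:=8r^2\lambda\qquad\text{for all } I\subseteq S,\ t\in S .\]
\end{lemma}

\begin{proof}
Put $Q_i=1-E_i$. Any two orthogonal projections satisfy $\|P+P'\|\leqslant1+\|PP'\|$, since $P+P'$ has the same norm as
$\left(\begin{smallmatrix}P&PP'\\P'P&P'\end{smallmatrix}\right)$. So for $i\neq j$ the operator $Q_i+Q_j$ vanishes on $\im E_{ij}$ and is at least $1-\lambda$ on the orthogonal complement. Therefore $(Q_i+Q_j)^2\geqslant(1-\lambda)(Q_i+Q_j)$, that is,
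\[Q_iQ_j+Q_jQ_i\geqslant-\lambda(Q_i+Q_j).\]
Summing, $D=\sum_{i\in I}Q_i$ satisfies $D^2\geqslant(1-r\lambda)D\geqslant\frac12D$. Its kernel is $\im E_I$ by \eqref{eq:image}, so $\|(1-E_I)v\|\leqslant2\|Dv\|$ for all $v$.

Let $\Pi_I$ be the product of the $E_i$, $i\in I$, in any order. Since $\|E_iE_j-E_jE_i\|\leqslant2\lambda$, moving $Q_i$ through the product until it meets $E_i$ gives $\|Q_i\Pi_I\|\leqslant2r\lambda$ for $i\in I$. As $E_I\Pi_I=E_I$, we get
\[\|\Pi_I-E_I\|=\|(1-E_I)\Pi_I\|\leqslant2\|D\Pi_I\|\leqslant4r^2\lambda .\]
If $t\notin I$, apply this to $\Pi_I$ and to $\Pi_IE_t$. If $t\in I$, there is nothing to prove.
\end{proof}

\begin{lemma}\label{lem:garland}
Let $X$ be a finite $\lambda$-expander of rank $r$ with $\lambda\leqslant1/(16r^4)$, and let $f\in C^k$ with $k\leqslant r-2$. Then $\|f+\delta g\|^2\leqslant2\|\delta f\|^2$ for some $g\in C^{k-1}$.
\end{lemma}

\begin{proof}
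The adjoint of $\delta$ is $(\delta^*h)_J=\sum_{j\notin J}\epsilon(j,J\cup j)E_{S\sm J}h_{J\cup j}$. For $i\in J$ and $j\notin J$, write $J_{ij}=(J\sm i)\cup j$. Then $\epsilon(j,J\cup j)\epsilon(i,J\cup j)=-\epsilon(i,J)\epsilon(j,J_{ij})$. So the $J$-component of $(\delta^*\delta+\delta\delta^*)f$ is
\[
|S\sm J|\,f_J+\sum_{i\in J}E_{(S\sm J)\cup i}f_J+\sum_{i\in J,\,j\notin J}\pm\bigl(E_{S\sm J}-E_{(S\sm J)\cup i}\bigr)f_{J_{ij}} .
\]
Since $i\notin J_{ij}$, we have $f_{J_{ij}}=E_if_{J_{ij}}$. By Lemma \ref{lem:angles}, each term of the last sum has norm at most $\eta\|f_{J_{ij}}\|$. As $J\neq S$, pairing with $f$ gives
\[\|\delta f\|^2+\|\delta^*f\|^2\geqslant(1-r^2\eta)\|f\|^2\geqslant\tfrac12\|f\|^2 .\]
Apply this to the element of $f+\delta C^{k-1}$ that is orthogonal to $\delta C^{k-1}$.
\end{proof}

\subsection{From the links to the complex}

\begin{lemma}\label{lem:local}
Fix $\nu\in\{0,1\}$ and $r\geqslant2$. Suppose that all finite $\lambda'$-expanders of rank less than $r$ satisfy $F_\nu(K)$, where $K\geqslant1$. Then there are $\lambda>0$ and $C$, depending only on $r,\lambda'$ and $K$, with the following property. If $X$ is a $\lambda$-expander of rank $r$, if $0\leqslant k\leqslant r-2$, and if $f\in C^k$ is $\nu$-minimal, then the functions $u_J=\psi_\nu(f_J)$ satisfy
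\[
\sum_J\|u_J\|^2\leqslant C\Bigl(w_\nu(\delta f)+\sum_J\|E_Su_J\|^2\Bigr).
\]
\end{lemma}

\begin{proof}
We take $\lambda\leqslant\min\{\lambda',1/(2r)\}$. Let $T\subseteq S$ with $1\leqslant|T|\leqslant k+1$, let $I=S\sm T$, and let $R$ be an $I$-residue. For $L\subseteq I$, let $\theta(L)=(-1)^{|\{(t,l)\in T\times L\,:\,t<l\}|}$. Define a cochain $f^R$ of degree $k-|T|$ on the corresponding link by
\[f^R_L=\theta(L)\,f_{T\cup L}|_R .\]
For $M\subseteq I$ with $|T\cup M|=k+2$, the definition of $\delta$ gives, on $R$,
\begin{equation}\label{eq:localdelta}
(\delta f^R)_M=\theta(M)(\delta f)_{T\cup M}+\sum_{t\in T}\pm f_{(T\sm t)\cup M}.
\end{equation}

The cochain $f^R$ is $\nu$-minimal. Indeed, a cochain of degree $k-|T|-1$ on the link has the form $g^R$, where $g\in C^{k-1}$ is supported in $R$ and $g_J=0$ unless $J\supseteq T$. Then $\delta g$ has the same two properties, and $(\delta g)^R=\delta g^R$ by \eqref{eq:localdelta} for $g$. So if adding $\delta g^R$ lowered $w_\nu(f^R)$, adding $\delta g$ would lower $w_\nu(f)$.

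The link has rank $|I|<r$, and $-1\leqslant k-|T|\leqslant|I|-2$. Hence $w_\nu(f^R)\leqslant Kw_\nu(\delta f^R)$. Put $e=\sum_{|J|=k+2}\psi_\nu((\delta f)_J)$. Letting $R$ vary and using \eqref{eq:subadd} and \eqref{eq:localdelta}, we obtain for every $J\supseteq T$ with $|J|=k+1$ the pointwise inequality
\begin{equation}\label{eq:pointwise}
0\leqslant E_Iu_J\leqslant Kr\Bigl(E_Ie+\sum_{t\in T}\ \sum_{J'\cap T=T\sm t}E_Iu_{J'}\Bigr),
\end{equation}
where $|J'|=k+1$. In the last sum $t\notin J'$, so $u_{J'}=E_tu_{J'}$. By Lemma \ref{lem:angles},
\[\|E_Iu_{J'}\|\leqslant\|E_{S\sm(T\sm t)}u_{J'}\|+\eta\|u_{J'}\| .\]

For $0\leqslant s\leqslant k+1$, let
\[a_s=\max\{\|E_{S\sm T}u_J\|\,:\,T\subseteq J,\ |T|=s,\ |J|=k+1\}.\]
Then $a_{k+1}=\max_J\|u_J\|$ and $a_0=\max_J\|E_Su_J\|$. Taking norms in \eqref{eq:pointwise} gives
\[a_s\leqslant c\,(\|e\|+a_{s-1}+\eta a_{k+1})\qquad(1\leqslant s\leqslant k+1),\]
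with $c=2^rr^2K$. Therefore $a_{k+1}\leqslant rc^r(\|e\|+a_0+\eta a_{k+1})$. Choose $\lambda$ so small that $rc^r\eta\leqslant\frac12$. Then $a_{k+1}\leqslant2rc^r(\|e\|+a_0)$. Finally, $0\leqslant e\leqslant2^r$ gives $\|e\|^2\leqslant2^rw_\nu(\delta f)$, and the lemma follows.
\end{proof}

\subsection{Truncation and rescaling}

\begin{lemma}\label{lem:F1}
For every $r$ there are $\lambda>0$ and $K$ such that every finite $\lambda$-expander of rank at most $r$ satisfies $F_1(K)$.
\end{lemma}

\begin{proof}
If $k=-1$, then $w_1(\delta f)=r\,w_1(f)$ in rank $r$. This settles the case $r=1$. We proceed by induction on $r$, and may assume that the rank is $r$ and $0\leqslant k\leqslant r-2$. Take $\lambda$ small enough for Lemmas \ref{lem:garland} and \ref{lem:local}. We claim that, for a constant $C'$ depending only on $r$,
\begin{equation}\label{eq:quadratic}
|f|_1\leqslant C'\bigl(w_1(\delta f)+|f|_1^2\bigr)\qquad\text{for all } f\in C^k .
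\end{equation}

We may assume that $f$ is $1$-minimal. Let $B$ be the set of chambers at which $|f_J|>1$ for some $J$. Since $\mu$ is a probability measure, $\|E_Su_J\|=\int u_J\,d\mu$. So Lemma \ref{lem:local} gives
\begin{equation}\label{eq:bad}
\mu(B)\leqslant\sum_J\|u_J\|^2\leqslant C\bigl(w_1(\delta f)+|f|_1^2\bigr).
\end{equation}
Let $f'\in C^k$ be obtained from $f$ by replacing all values of modulus greater than $1$ by $0$. Every value of $\delta f'$ has modulus at most $r$, and $\delta f'=\delta f$ outside $B$. As $x^2\leqslant r^2\psi_1(x)$ for $|x|\leqslant r$, it follows that
\[\|\delta f'\|^2\leqslant r^2w_1(\delta f)+2^rr^2\mu(B).\]
By Lemma \ref{lem:garland} there is $g$ with $\|f'+\delta g\|^2\leqslant2\|\delta f'\|^2$. Outside $B$ we have $f+\delta g=f'+\delta g$. Hence
\[|f|_1\leqslant w_1(f+\delta g)\leqslant2^r\mu(B)+2\|\delta f'\|^2 .\]
Together with \eqref{eq:bad}, this proves \eqref{eq:quadratic}.

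Put $\kappa=1/(2C')$. If $|f|_1\leqslant\kappa$, then \eqref{eq:quadratic} gives $|f|_1\leqslant2C'w_1(\delta f)$. Suppose that $|f|_1>\kappa$. The function $s\mapsto|sf|_1$ is continuous, because $\psi_1$ is Lipschitz, and it vanishes at $0$. So $|sf|_1=\kappa$ for some $s\in(0,1)$, and
\[\kappa\leqslant2C'w_1(s\,\delta f)\leqslant2C'w_1(\delta f).\]
Since $|f|_1\leqslant2^r$ for every $f$, we conclude that $|f|_1\leqslant2^r(2C')^2w_1(\delta f)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:filling}]
Let $X$ be finite and satisfy $F_1(K)$. We show that it satisfies $F_0(K)$. Let $f\in C^k$ with $k\leqslant r-2$. For each integer $s\geqslant1$ choose $g_s$ with
\[w_1\bigl(s(f+\delta g_s)\bigr)\leqslant Kw_1(s\,\delta f)\leqslant Kw_0(\delta f).\]
The set of pairs $(J,\text{chamber})$ at which $|f+\delta g_s|>1/s$ has measure at most $Kw_0(\delta f)$. For infinitely many $s$ it is the same set $D$. So the restriction of $f$ to the complement of $D$ is a limit of restrictions of coboundaries. These restrictions form a finite-dimensional vector space, which is closed. Hence some $f+\delta g$ is supported in $D$, and $|f|_0\leqslant Kw_0(\delta f)$.

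By Lemma \ref{lem:F1}, this proves the proposition for finite complexes. Now let $X$ be infinite. Then $C^{-1}=0$ and $E_S=0$. For $k\geqslant0$ and a $0$-minimal $f$, Lemma \ref{lem:local} with $\nu=0$ gives $w_0(f)=\sum_J\|u_J\|^2\leqslant Cw_0(\delta f)$, provided $\lambda$ is small enough.
\end{proof}

\section{The dimension of quotients}\label{sec:quot}

In this section we prove Theorem \ref{thm:B}. Let $\lambda$ and $K$ be given by Proposition \ref{prop:filling} for $r=n+1\geqslant3$. Let $X$ be a finite $\lambda$-expander of dimension $n$, with universal cover $\widetilde X$ and fundamental group $G$. For a $\Q G$-module $V$, the groups $H^k(X;V)$ are computed by $\Hom_G(C_*(\widetilde X),V)$. Each $C_k(\widetilde X)$ is finitely generated and free. So these functors commute with direct sums and direct limits, and short exact sequences of modules give long exact sequences.

\subsection{Resolutions}
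Call a $\Q G$-module $V$ \emph{good} if $H^k(X;V)=0$ for all $k<n$. Direct sums and direct limits of good modules are good.

\begin{lemma}\label{lem:good}
If $H<G$ has infinite index, then $\Q[G/H]$ is good.
\end{lemma}

\begin{proof}
Let $Z=H\backslash\widetilde X$. Taking the coefficient of the coset $H$ identifies $\Hom_G(C_*(\widetilde X),\Q[G/H])$ with $C^*_c(Z;\Q)$. The complex $Z$ is an infinite $\lambda$-expander. By Proposition \ref{prop:filling}, every real compactly supported cocycle $f$ of degree $k<n$ has $|f|_0=0$, so it is a coboundary. Thus $H^k_c(Z;\Q)\otimes\R=H^k_c(Z;\R)=0$.
\end{proof}

\begin{lemma}\label{lem:shift}
There is no exact sequence $0\to V_d\to\dots\to V_0\to\Q\to0$ of $\Q G$-modules with $d<n$ and all $V_i$ good.
\end{lemma}

\begin{proof}
Split such a sequence into short exact sequences $0\to W_{i+1}\to V_i\to W_i\to0$ for $0\leqslant i<d$, with $W_0=\Q$ and $W_d=V_d$. Since $H^i(X;V_i)=0$, the connecting map $H^i(X;W_i)\to H^{i+1}(X;W_{i+1})$ is injective. So $\Q=H^0(X;\Q)$ embeds in $H^d(X;V_d)=0$, which is absurd.
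\end{proof}

\begin{proof}[Proof of properties \textup{(i)} and \textup{(iii)}]
Let $\bg$ be an infinite quotient of $G$. Then $\Q\bg$ is good by Lemma \ref{lem:good}. By Lazard's theorem every flat $\Q\bg$-module is a direct limit of free ones, so it is good as well. Lemma \ref{lem:shift} now gives $\hd_\Q(\bg)\geqslant n$. For the relative statement, take $V_0=\bigoplus_{H\in\mathcal H}\Q[\bg/H]$, which is good, followed by a flat resolution of $\Delta$.

Suppose that $G$ acts without finite orbits on a $\Q$-acyclic complex $Y$. Then all cell stabilizers have infinite index, so each $C_i(Y;\Q)$ is good. Lemma \ref{lem:shift}, applied to the augmented chain complex, gives $\dim Y\geqslant n$.
\end{proof}

\subsection{Asymptotic dimension}
Fix a subgroup $H<G$ of infinite index and let $Z=H\backslash\widetilde X$. We give the vertex set of $Z$ the edge-path metric, so that it is quasi-isometric to the Schreier graph of $H$. Cochains have real coefficients. A cochain is \emph{supported in} a set of vertices if it vanishes on all simplices not contained in that set.

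\begin{lemma}\label{lem:ball}
For every $R$ there is $R'$ with the following property. If $1\leqslant k<n$ and $z\in C^k_c(Z)$ is a cocycle supported in a ball $B(x,R)$, then $z=\delta g$ for some $g$ supported in $B(x,R')$.
\end{lemma}

\begin{proof}
Since $Z$ covers a finite complex, $w_0(z)$ is bounded in terms of $R$. By Proposition \ref{prop:filling}, $z=\delta g$ for a $0$-minimal $g$, and $w_0(g)\leqslant Kw_0(z)$. Call two $(k-1)$-simplices adjacent if they are faces of one $k$-simplex, and divide the support of $g$ into components accordingly. The restrictions of $g$ to different components have coboundaries with disjoint supports. None of these restrictions is a cocycle: it would then be a coboundary, and discarding it would contradict minimality. So every component contains a face of a simplex on which $z\neq0$. Each component has at most $w_0(g)$ simplices, and we can take $R'=R+Kw_0(z)+1$, with $w_0(z)$ replaced by its bound.
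\end{proof}

\begin{proof}[Proof of property \textup{(ii)}]
Suppose that $\asdim Z\leqslant n-1$. Then the vertices of $Z$ can be partitioned into non-empty sets of uniformly bounded diameter such that each simplex meets at most $n$ of them. Let $\varphi$ send a vertex to the set containing it, and let $Y$ be the simplicial complex formed by the images of the simplices of $Z$. Then $\dim Y\leqslant n-1$, and every simplex of $Y$ has finite preimage. So $Y$ is locally finite and there is a cochain map $\varphi^*\colon C^*_c(Y)\to C^*_c(Z)$.

For each simplex $\sigma$ of $Y$, fix an orientation, let $\sigma^*$ be the dual cochain, and choose a vertex $x_\sigma$ of $Z$ with $\varphi(x_\sigma)\in\sigma$. Below, ``bounded'' means bounded independently of the simplices involved. The cochain $\varphi^*\sigma^*$ is supported in a ball of bounded radius about $x_\sigma$. If $\sigma\subseteq\tau$, the distance from $x_\sigma$ to $x_\tau$ is bounded.

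We construct linear maps $h\colon C^k_c(Y)\to C^{k-1}_c(Z)$ such that
\[\varphi^*=\delta h+h\delta\]
and each $h\sigma^*$ is supported in a ball of bounded radius about $x_\sigma$. We use descending induction on $k$, starting with $h=0$ for $k\geqslant n$. Let $\sigma$ have dimension $k<n$, and put $z=\varphi^*\sigma^*-h\delta\sigma^*$. Then
\[\delta z=(\varphi^*-\delta h)\delta\sigma^*=h\delta\delta\sigma^*=0,\]
and $z$ is supported in a ball of bounded radius about $x_\sigma$. If $k\geqslant1$, Lemma \ref{lem:ball} provides $h\sigma^*$. If $k=0$, then $z=0$ because $Z$ is connected and infinite, and we put $h\sigma^*=0$.

Thus $\varphi^*c=h\delta c$ for every $c\in C^0_c(Y)$. Fix a vertex $x$ of $Z$. Only finitely many edges $\sigma$ of $Y$ have $(h\sigma^*)(x)\neq0$. Let $c$ be the indicator function of a finite set of vertices containing $\varphi(x)$ and the endpoints of all these edges. Then $\delta c$ vanishes on these edges, so
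\[1=(\varphi^*c)(x)=(h\delta c)(x)=0 .\]
This contradiction proves (ii) and completes the proof of Theorem \ref{thm:B}.
\end{proof}

\section{Constructing hyperbolic examples}\label{sec:construct}

\begin{proposition}\label{prop:construct}
Let $n\geqslant2$, $N\geqslant4$ and $\lambda>0$. There is a finite $\lambda$-expander $X$ of dimension $n$ that is flag, has no induced cycle of length $m$ for $4\leqslant m\leqslant N$, and satisfies $H_n(X;\Q)\neq0$.
\end{proposition}

Throughout this section $S=\{0,\dots,n\}$, and $p$ is a prime which will be taken large at the end.

\subsection{Functions indexed by trees}
Let $F$ be the free product of the cyclic groups $A_i=\{x_i(t):t\in\F_p\}$, $i\in S$, where $x_i(s)x_i(t)=x_i(s+t)$. For $I\subseteq S$, let $\rho_I\colon F\to F$ fix $A_i$ for $i\in I$ and kill the other factors.

By a \emph{forest} we mean a finite forest with oriented edges and with vertices labelled by $S$, such that adjacent vertices have different labels. A \emph{tree} is a non-empty connected forest, and $|T|$ is its number of vertices. For a forest $T$ and a word $g=x_{i_1}(t_1)\cdots x_{i_\ell}(t_\ell)$, define
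\[
c_T(g)=\sum_\pi\ \prod_{v\in T}t_{\pi(v)}\ \in\F_p .
\]
The sum is over all maps $\pi$ from the vertices of $T$ to $\{1,\dots,\ell\}$ such that each $v$ has label $i_{\pi(v)}$, and $\pi(u)<\pi(v)$ for each edge $u\to v$. The function $c_T$ is the product of the functions of the components of $T$, and $c_\emptyset=1$.

\begin{lemma}\label{lem:trees}
The function $c_T$ is well defined on $F$, and the following hold.
\begin{enumerate}
\item[(a)] We have
\[c_T(g_1\cdots g_m)=\sum_\kappa\prod_{j=1}^m c_{\kappa^{-1}(j)}(g_j).\]
Here $\kappa$ runs over the maps from the vertices of $T$ to $\{1,\dots,m\}$ with $\kappa(u)\leqslant\kappa(v)$ for each edge $u\to v$, and $\kappa^{-1}(j)$ is regarded as an induced subforest.
\item[(b)] If $T'$ is obtained from $T$ by reversing an edge and $T''$ by deleting that edge, then $c_T+c_{T'}=c_{T''}$.
\item[(c)] If all labels of $T$ lie in $I$, then $c_T\circ\rho_I=c_T$. Otherwise $c_T\circ\rho_I=0$.
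\end{enumerate}
\end{lemma}

\begin{proof}
Deleting a letter $x_i(0)$ does not change the sum. Suppose that we split a letter $x_i(s+t)$ as $x_i(s)x_i(t)$. The vertices that $\pi$ sends to this letter have the same label, so no two are adjacent. They can therefore be distributed between the two new letters independently, and the sum is again unchanged. So $c_T$ is well defined. For (a), concatenate words for the $g_j$ and record the word into which each vertex is sent. For (b), the endpoints of an edge have different labels, so they are sent to different positions, in one of two possible orders. Part (c) is clear.
\end{proof}

\subsection{A finite $p$-group}
Let $\T$ be the set of trees $T$ with the following property:
\begin{center}
every subtree of $T$ that uses $s$ distinct labels has at most $N^{s-1}$ vertices.
\end{center}
Up to isomorphism $\T$ is finite. It does not depend on $p$, and it is closed under taking subtrees and reversing edges. Declare $g,g'\in F$ equivalent if $c_T(g)=c_T(g')$ for all $T\in\T$. By Lemma \ref{lem:trees}(a), this relation is compatible with multiplication. So the equivalence classes form a finite quotient group $U$ of $F$.

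The functions $c_T$ for $T\in\T$ descend to $U$, and an element of $U$ is trivial if and only if they all vanish on it. The one-vertex tree with label $i$ gives a homomorphism $c_i\colon U\to\F_p$ that is injective on $A_i$ and trivial on the other factors. We identify $A_i$ with its image in $U$.

Let $U_I=\langle A_i:i\in I\rangle\leqslant U$. By Lemma \ref{lem:trees}(c), $\rho_I$ descends to a retraction $U\to U_I$. Since $\rho_I\rho_J=\rho_{I\cap J}$, we have
\begin{equation}\label{eq:intersect}
U_I\cap U_J=U_{I\cap J}.
\end{equation}
Also, if a tree $T\in\T$ has a label outside $I$, then $c_T$ vanishes on $U_I$.

\begin{lemma}\label{lem:class}
$U$ is a $p$-group, and each $U_{\{i,j\}}$ has nilpotency class at most $N$.
\end{lemma}

\begin{proof}
Let $U^{(d)}$ be the set of $g\in U$ with $c_T(g)=0$ for all $T\in\T$ with $|T|\leqslant d$. It is a normal subgroup, being the kernel of the quotient defined by these trees. If $g\in U^{(d-1)}$, $h\in U$ and $|T|\leqslant d$, then Lemma \ref{lem:trees}(a) gives
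\[c_T(gh)=c_T(g)+c_T(h)=c_T(hg).\]
So $U^{(d-1)}/U^{(d)}$ is central in $U/U^{(d)}$ and embeds in a power of $\F_p$. We have $U^{(0)}=U$, and $U^{(d)}=1$ for large $d$. Finally, a tree in $\T$ with labels in $\{i,j\}$ has at most $N$ vertices, so $U_{\{i,j\}}\cap U^{(N)}=1$.
\end{proof}

For $a,b\in S$, possibly equal, call a tree \emph{$(a,b)$-marked} if it contains a directed path, possibly of length zero, from a vertex labelled $a$ to a vertex labelled $b$.

\begin{lemma}\label{lem:double}
If $g\in U$ does not lie in $U_{S\sm a}U_{S\sm b}$, then $c_T(g)\neq0$ for some $(a,b)$-marked $T\in\T$.
\end{lemma}

\begin{proof}
Let $W$ be the set of $g\in U$ on which $c_T$ vanishes for all $(a,b)$-marked $T\in\T$. We first show that $\alpha g\beta\in W$ whenever $g\in W$, $\alpha\in U_{S\sm a}$ and $\beta\in U_{S\sm b}$. Let $T$ be marked by a path from $y$ to $z$, and expand $c_T(\alpha g\beta)$ by Lemma \ref{lem:trees}(a). A non-zero term has $\kappa(y)\neq1$ and $\kappa(z)\neq3$, so $\kappa=2$ on the whole path. But then a component of $\kappa^{-1}(2)$ is marked, and the term vanishes after all.

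Now let $g\in W$, and put
\[g'=\rho_{S\sm a}(g)^{-1}g,\qquad g''=g'\rho_{S\sm b}(g')^{-1}.\]
Then $g''\in W$. As the retractions commute, $\rho_{S\sm a}(g'')=\rho_{S\sm b}(g'')=1$. Suppose that $g''\neq1$, and choose $T\in\T$ with $c_T(g'')\neq0$ and $|T|$ least. By Lemma \ref{lem:trees}(c), both $a$ and $b$ occur as labels of $T$. By Lemma \ref{lem:trees}(b) and the minimality of $|T|$, reversing an edge only changes the sign of $c_T(g'')$. So we can reorient $T$ to make it $(a,b)$-marked, which contradicts $g''\in W$. Hence $g''=1$, and $g=\rho_{S\sm a}(g)\rho_{S\sm b}(g')\in U_{S\sm a}U_{S\sm b}$.
\end{proof}

\begin{lemma}\label{lem:product}
Let $m\leqslant N$, and let $i_0,\dots,i_{m+1}\in S$ with $i_j\neq i_{j+1}$ for all $j$. Suppose that
\[g_j\in U_{S\sm i_j}\quad\text{and}\quad g_j\notin U_{S\sm i_{j-1}}U_{S\sm i_{j+1}}\qquad(1\leqslant j\leqslant m).\]
Then $g_1\cdots g_m\neq1$.
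\end{lemma}

\begin{proof}
By Lemma \ref{lem:double}, there is an $(i_{j-1},i_{j+1})$-marked tree $T_j\in\T$ with $c_{T_j}(g_j)\neq0$. Choose one with $|T_j|$ least, and fix in it a directed path from a vertex $y_j$ labelled $i_{j-1}$ to a vertex $z_j$ labelled $i_{j+1}$. Since $g_j\in U_{S\sm i_j}$, the label $i_j$ does not occur in $T_j$. Join the $T_j$ into one tree $T$ by new edges $z_j\to y_{j+1}$ for $1\leqslant j<m$. The endpoints of such an edge have the distinct labels $i_{j+1}$ and $i_j$.

We check that $T\in\T$. Let $T'$ be a subtree that uses $s$ labels and lies in no single $T_j$. If $T'$ meets $T_j$, then it contains $z_{j-1}$ or $y_{j+1}$, and both have label $i_j$. So the subtree $T'\cap T_j$ uses at most $s-1$ labels and has at most $N^{s-2}$ vertices. Therefore $|T'|\leqslant mN^{s-2}\leqslant N^{s-1}$.

Expand $c_T(g_1\cdots g_m)$ by Lemma \ref{lem:trees}(a), and let $\kappa$ give a non-zero term. Then no vertex labelled $i_j$ is sent to $j$. We have $\kappa(y_1)\geqslant1$. If $\kappa(y_j)\geqslant j$, then
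\[\kappa(y_{j+1})\geqslant\kappa(z_j)\geqslant\kappa(y_j)\geqslant j,\]
and the label of $y_{j+1}$ forces $\kappa(y_{j+1})\geqslant j+1$. So $\kappa(y_j)\geqslant j$ for all $j$. In the same way, starting from $\kappa(z_m)\leqslant m$, we get $\kappa(z_j)\leqslant j$ for all $j$. Thus $\kappa=j$ on the path from $y_j$ to $z_j$.

In particular $\kappa$ takes different values at the two ends of each new edge. So the component of $\kappa^{-1}(j)$ containing the $j$th path is a subtree of $T_j$. It is $(i_{j-1},i_{j+1})$-marked, and its function is non-zero at $g_j$. By minimality it is all of $T_j$. Hence only one $\kappa$ contributes, and
\[c_T(g_1\cdots g_m)=\prod_{j=1}^mc_{T_j}(g_j)\neq0 .\qedhere\]
\end{proof}

\subsection{The spectral gap}
For a subgroup $A$ of a finite group acting on a Hilbert space, write $P_A$ for the orthogonal projection onto the $A$-invariant vectors. The following estimate and its proof are taken from \cite{EJK}.

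\begin{lemma}\label{lem:nilpotent}
Put $\varepsilon_1=0$ and $\varepsilon_d=(p^{-1}+\varepsilon_{d-1})^{1/2}$. Let $\Gamma$ be a finite $p$-group of class at most $d$ generated by subgroups $A$ and $B$. Then $\|P_AP_B\|\leqslant\varepsilon_d$ in every finite-dimensional unitary representation $V$ of $\Gamma$ without non-zero invariant vectors.
\end{lemma}

\begin{proof}
We may assume that $V$ is irreducible. If $\dim V=1$, then $P_A=0$ or $P_B=0$. This covers the case $d=1$. Otherwise $\dim V\geqslant p$. Let $u\in V^A$ and $v\in V^B$ be unit vectors, so that $|\langle u,v\rangle|^2=\langle u\otimes\bar u,v\otimes\bar v\rangle$. The centre of $\Gamma$ acts trivially on $V\otimes\overline V$, which is therefore a representation of a group of class at most $d-1$. The components of $u\otimes\bar u$ and $v\otimes\bar v$ on the line of invariant vectors contribute $1/\dim V$ to the inner product. By induction, the remaining components contribute at most $\varepsilon_{d-1}$ in modulus.
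\end{proof}

\subsection{The coset complex}

\begin{proof}[Proof of Proposition \ref{prop:construct}]
For $I\subseteq S$, let $X_I$ be the simplicial complex whose vertices of type $i\in I$ are the cosets $gU_{I\sm i}$ with $g\in U_I$. A set of vertices spans a simplex if the cosets have a common element. Put $X=X_S$. By \eqref{eq:intersect}, the simplices of $X$ of type $J$ correspond to the cosets $gU_{S\sm J}$. So the chambers are the elements of $U$, the $I$-residues are the cosets of $U_I$, and the link of a simplex of type $S\sm I$ is isomorphic to $X_I$. For $|I|\geqslant2$ the complex $X_I$ is connected, since $U_I$ is generated by the $A_i$ with $i\in I$. Thus $X$ is a finite partite complex of dimension $n$.

\emph{Expansion.} On an $\{i,j\}$-residue, $E_i$, $E_j$ and $E_{ij}$ are the projections $P_{A_i}$, $P_{A_j}$ and $P_{U_{\{i,j\}}}$ in the right regular representation of $U_{\{i,j\}}$. Lemmas \ref{lem:class} and \ref{lem:nilpotent} give $\|E_iE_j-E_{ij}\|\leqslant\varepsilon_N$. For fixed $N$ we have $\varepsilon_N\to0$ as $p\to\infty$. Choose $p$ with $\varepsilon_N\leqslant\lambda$.

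\emph{The flag property.} A minimal set of pairwise adjacent vertices not spanning a simplex would give, in some link, three pairwise adjacent vertices not spanning a triangle. So let $v_1,v_2,v_3$ be pairwise adjacent vertices of some $X_I$, of types $a,b,c$. After translating, $v_1=U_{I\sm a}$ and $v_2=U_{I\sm b}$. Choose $g\in v_1\cap v_3$ and $h\in v_2\cap v_3$, so that $g^{-1}h\in U_{I\sm c}$. Applying $\rho=\rho_{I\sm a}$ gives $g^{-1}\rho(h)\in U_{I\sm c}$. Thus $\rho(h)\in v_3$. Also $\rho(h)\in U_{I\sm\{a,b\}}=v_1\cap v_2$, so the three vertices span a triangle.

\emph{Short cycles.} Suppose that $v_1,\dots,v_m$ is an induced cycle with $4\leqslant m\leqslant N$, with indices modulo $m$. Let $i_j$ be the type of $v_j$, so that $i_j\neq i_{j+1}$. Choose $h_j\in v_j\cap v_{j+1}$ and put $g_j=h_{j-1}^{-1}h_j\in U_{S\sm i_j}$. Then $g_1\cdots g_m=1$. The vertices $v_{j-1}=h_{j-1}U_{S\sm i_{j-1}}$ and $v_{j+1}=h_jU_{S\sm i_{j+1}}$ are distinct and not adjacent, so these cosets are disjoint. This means that $g_j\notin U_{S\sm i_{j-1}}U_{S\sm i_{j+1}}$, which contradicts Lemma \ref{lem:product}.

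\emph{Top homology.} Let $\chi\colon\F_p\to\Q$ be a non-zero function with sum zero. Orient the chambers by the order of the types, and give the chamber $g\in U$ the coefficient $\prod_{i\in S}\chi(c_i(g))$. These coefficients sum to zero on every coset of every $A_i$, so they define an $n$-cycle. It is non-zero because $(c_i)_{i\in S}$ maps $U$ onto $\F_p^S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $\lambda$ from Theorem \ref{thm:B}, and take $X$ from Proposition \ref{prop:construct} with $N=6$. Then $X$ is $7$-large. By Theorem \ref{thm:JS}, $G_n=\pi_1(X)$ is hyperbolic and $X$ is a classifying space for it. So $G_n$ is torsion-free, and $\cd(G_n)=n$ because $H_n(X;\Q)\neq0$. Every finite connected cover of $X$ is an aspherical $\lambda$-expander, and Theorem \ref{thm:B} applied to these covers gives (i)--(iv).
\end{proof}

\section{Some applications}\label{sec:appl}

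Since $\cd(G_n)\geqslant2$, the hyperbolic group $G_n$ is non-elementary, and hence acylindrically hyperbolic.

\subsection{Dimensions of quotients}

\begin{proof}[Proof of Corollary \ref{cor:spectrum}]
A non-trivial finite group has infinite cohomological dimension. So by Theorem \ref{thm:A}(i), no value below $n$ occurs. For $n\leqslant m<\infty$, apply Theorem \ref{thm:PS}(a) with $C=G_m$. The resulting hyperbolic quotient of $G_n$ contains $G_m$ and has cohomological dimension at most $m$, hence exactly $m$. Taking $C$ finite and non-trivial gives the value $\infty$. The last assertion follows from Theorem \ref{thm:A}(ii) and the equality $\asdim(\bg)=\dim\partial\bg+1$ for infinite hyperbolic groups \cite{BL}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:AH}]
Apply Theorem \ref{thm:PS}(b) to $G$ and $G_n$. The group $G_n$ is of type $FP_\infty$. The common quotient $\bg$ is infinite, and it inherits (i)--(iii) from $G_n$.
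\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:infinite}]
By a theorem of Minasyan and Osin \cite[Theorem 1.1]{MO}, every countable family of countable acylindrically hyperbolic groups has a common finitely generated acylindrically hyperbolic quotient. Apply this to the given group together with all the $G_n$.
\end{proof}

\subsection{Global fixed points}\label{sec:fixed}
The next statement is the only one in this paper that relies on the recent construction \cite{OAI} of a torsion-free hyperbolic group $\Lambda$ that is not residually finite.

\begin{corollary}
For every $n$ there is a non-elementary torsion-free hyperbolic group that has a global fixed point in every action on a $\Q$-acyclic complex of dimension less than $n$. All its non-trivial quotients have rational homological dimension and asymptotic dimension at least $n$.
\end{corollary}

\begin{proof}
We may assume that $n\geqslant2$. Let $R$ be the intersection of the finite index subgroups of $\Lambda$. It is a non-trivial normal subgroup of a non-cyclic torsion-free hyperbolic group, so it is not cyclic. By a theorem of Olshanskii \cite[Theorem 2]{Ols93}, given finitely many non-cyclic subgroups of a torsion-free hyperbolic group, there is a non-elementary torsion-free hyperbolic quotient onto which each of them surjects. Apply this to the subgroups $G_n$ and $R$ of $G_n\ast\Lambda$, and call the quotient $\bg$.

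Any homomorphism from $\bg$ to a finite group gives a homomorphism on $\Lambda$, which must kill $R$. As $R$ surjects onto $\bg$, the homomorphism is trivial. So the finite orbits of $\bg$ are fixed points, and its non-trivial quotients are infinite. Since $\bg$ is a quotient of $G_n$, the result follows from Theorem \ref{thm:A}.
\end{proof}

\subsection{Positive characteristic}
The proof of Proposition \ref{prop:filling} uses the absolute value on $\R$, and it gives no information over a prescribed finite field.

\begin{question}
Does Theorem \ref{thm:A} hold with $\F_2$ in place of $\Q$?
\end{question}

\end{document}
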